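\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}

\newcommand{\CC}{\mathbf{C}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\mA}{\mathcal{A}}
\newcommand{\mC}{\mathcal{C}}
\newcommand{\mP}{\mathcal{P}}
\newcommand{\spinc}{\mathfrak{s}}
\newcommand{\tX}{\widetilde{X}}
\renewcommand{\phi}{\varphi}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lma}[equation]{Lemma}
\newtheorem{prp}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{ass}[equation]{Assumption}
\newtheorem{dfn}[equation]{Definition}
\newtheorem{exm}[equation]{Example}

\title{Entire pseudoholomorphic curves in nilmanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bangert proved that an almost complex structure on a torus which is tamed by a linear symplectic form admits an entire curve. We show that, on a nilmanifold of any dimension, an almost complex structure tamed by a left-invariant symplectic form admits an entire curve through every point. This proves a conjecture of Nguyen. On a torus any two points are joined by a chain of entire curves, so the Kobayashi pseudodistance vanishes. In dimension four we also remove the hypothesis on the symplectic form: every almost K\"ahler structure on $T^4$, or on any $T^2$-bundle over $T^2$, admits an entire curve.
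\end{abstract}
\maketitle

\section{Introduction}

Pseudoholomorphic curves have been central to symplectic topology since the work of Gromov \cite{Gro85}, but some of the simplest symplectic manifolds need not contain any closed ones. A generic complex torus of dimension at least two has no compact curve. It does have many \emph{entire curves}, that is, non-constant holomorphic maps from $\CC$. Moser \cite{Mos} studied their persistence under small non-integrable perturbations, and Bangert \cite{Ban} proved that at least one exists for every almost complex structure tamed by a linear symplectic form. Gromov \cite{Gro00} then proposed a theory of such curves, with the eventual aim of showing that every symplectic form on $T^4$ is standard (see the introduction of \cite{Ngu}).

Bangert's theorem has been extended several times. Li and Wu \cite{LW} adapted the proof to asymptotically standard symplectic manifolds. Cattalani \cite{Cat} treated $M\times T^2$ when $M$ is symplectically aspherical, retracts onto a Lagrangian and has at most quadratic homological Dehn function. Fuchs and Yang weakened these hypotheses to the existence of a weakly exact Lagrangian (see \cite[Section 2.3]{Ngu}). Most recently, Nguyen \cite{Ngu} treated a class of surface bundles over $T^2$. His theorem covers invariant forms on the Kodaira--Thurston manifold, about which Cattalani had asked. Among invariant forms on $T^2$-bundles over $T^2$ it leaves only the geometry $\mathrm{Nil}^4$, which he states as a conjecture. He also asks for entire curves through prescribed sets. To our knowledge it was not known, even for tori, that entire curves pass through every point. Nor was there an existence theorem for an arbitrary symplectic form on $T^4$, which is the case Gromov's proposal needs.

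A related argument appears in the work of Evans and K\k{e}dra \cite{EK} on closed tori in the Kodaira--Thurston manifold. For a left-invariant almost complex structure, they divide a pseudoholomorphic torus by the homomorphism in its homotopy class and apply a maximum principle to the quotient. In suitable coordinates their tori have one period in the centre of the group. A non-zero count is obtained only by letting the symplectic form move in a twistor family. Our cylinders have a central period but no second one. No family is needed, and a maximum principle holds for \emph{every} tame almost complex structure.

\begin{dfn}
A \emph{symplectic nilmanifold} is a quotient $X=\Gamma\backslash N$ of a simply-connected nilpotent Lie group by a cocompact lattice, with a symplectic form $\omega$ induced by a left-invariant form on $N$. An almost complex structure $J$ is \emph{tame} if $\omega(w,Jw)>0$ for $w\neq0$. It is not assumed to be invariant.
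\end{dfn}

The lattice always contains non-trivial central elements of $N$ \cite[Chapter II]{Rag}.

\begin{thm}\label{thm:nil}
Let $X=\Gamma\backslash N$ be a symplectic nilmanifold, let $J$ be tame and let $\gamma\in\Gamma\setminus\{1\}$ be central in $N$. For every $x\in X$ there is a $J$-holomorphic map
\[u\colon\RR\times S^1\to X,\qquad u(0,0)=x,\]
with bounded derivative, whose loops $u(s,\cdot)$ represent $\gamma$. In particular there is an entire curve through every point of $X$.
\end{thm}

On a torus every element of $\Gamma$ is central, and we get more.

\begin{thm}\label{thm:torus}
Let $J$ be an almost complex structure on $T^{2n}$ tamed by a linear symplectic form. Any two points are joined by a chain of at most $2n$ entire curves. In particular the Kobayashi pseudodistance of $(T^{2n},J)$ is identically zero.
\end{thm}

In dimension four we can dispense with the invariance of $\omega$.

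\begin{thm}\label{thm:four}
Let $X$ be the total space of a $T^2$-bundle over $T^2$, for example $T^4$ or any four-dimensional nilmanifold. Let $\omega$ be an arbitrary symplectic form on $X$ and let $J$ be compatible with $\omega$. Then $(X,J)$ admits an entire curve.
\end{thm}

We do not assume that $\omega$ can be deformed to an invariant form, so there is no model structure from which to continue curves. They come instead from the Seiberg--Witten equations.

Here are two illustrations of Theorem \ref{thm:nil}.

\begin{exm}
If $J$ is left-invariant and $\gamma=\exp(\zeta)$, then a cylinder through $\Gamma g$ is given by $u(s,t)=\Gamma g\exp(t\zeta-sJ\zeta)$. This translate of a homomorphism need not close up in the $s$-direction.
\end{exm}

\begin{exm}
The Lie algebra of $\mathrm{Nil}^4$ has brackets $[e_1,e_2]=e_3$ and $[e_1,e_3]=e_4$, and $e^1\wedge e^4+e^2\wedge e^3$ is symplectic. The torus fibres of a compact quotient are tangent to $e_3,e_4$ and are Lagrangian, which is why the method of \cite{Ngu} does not apply. Theorem \ref{thm:nil}, with $\gamma\in\exp(\RR e_4)$, proves the conjecture made there.
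\end{exm}

\subsection*{Outline of proof of Theorems \ref{thm:nil} and \ref{thm:torus}}
\begin{itemize}
\item Write $u(s,t)=\exp(t\zeta)v(s,t)$. The quotient $v$ consists of contractible loops and solves a Cauchy--Riemann equation with a bounded inhomogeneous term.
\item Switch this term off for large $|s|$ and consider solutions on the sphere. The symplectic area enclosed by $v(s,\cdot)$ obeys a maximum principle. This bounds $dv$ independently of the cut-off (Proposition \ref{prp:max}).
\item Continue solutions from the constant maps, keeping point constraints, and remove the cut-off.
\end{itemize}
Continuation arguments of this type go back to Gromov \cite{Gro85} and Hofer--Viterbo \cite{HV}, and twisting by a loop of symplectomorphisms is familiar from Seidel \cite{Sei}. It is the uniform bound which lets us keep the point constraints in the limit.

\subsection*{Outline of proof of Theorem \ref{thm:four}}
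For an invariant metric on $T^4$ or the Kodaira--Thurston manifold, the twistor family of \cite{EK} is the sphere of self-dual harmonic forms. A count over this sphere does not say which member carries the curves. Giving up a period lets us select one.
\begin{itemize}
\item Unwrap $X$ to $T^3\times\RR$ and cap off a long piece to obtain $T^2\times S^2$. Among the classes of self-dual harmonic forms, only the multiples of $[\omega]$ extend over the caps. We extend $\omega$ itself, allowing zeros in the caps (Lemma \ref{lma:caps}).
\item A theorem of Taubes gives a curve which crosses the long piece, with a sharp bound on its area per period (Proposition \ref{prp:cross}).
\item Pass to a recurrent limit and close it up in finite covers of $X$. The area bound and the adjunction formula give curves whose genus is small compared with their area. Brody's lemma then applies.
\end{itemize}
Translates of a long curve are used to produce invariant objects in a similar way by Fish--Hofer \cite{FH} and Cristofaro-Gardiner--Prasad \cite{CGP}.

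\subsection*{Generalisations}
The proof of Theorem \ref{thm:nil} applies to any closed symplectically aspherical manifold with a loop of symplectomorphisms whose orbits are not contractible (Theorem \ref{thm:loop}). This includes $M\times T^2$ for every closed symplectically aspherical $M$, with no Lagrangian hypothesis.

Theorem \ref{thm:four} uses compatibility of $J$. It extends to any tame $J$ for which Donaldson's tamed-to-compatible question \cite{Don} has a positive answer, but we do not address that question. It does not locate the entire curve, and it does not show that $\omega$ is standard. Both methods need an infinite fundamental group, so they say nothing about the K3 surface.

\subsection*{Outline of the paper}
\begin{itemize}
\item Section \ref{sec:back} collects the results we quote.
\item Section \ref{sec:max} proves the maximum principle.
\item Section \ref{sec:cyl} proves Theorems \ref{thm:nil} and \ref{thm:torus}.
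\item Section \ref{sec:neck} constructs long curves for an arbitrary symplectic form on a torus bundle.
\item Section \ref{sec:close} closes them up and proves Theorem \ref{thm:four}.
\end{itemize}

\subsection*{Notation}
We write $S^1=\RR/\ZZ$ and use flat coordinates $(s,t)$ on $\RR\times S^1$. Almost complex structures are smooth. A tensor and its pullback to a covering space have the same name. Cohomology has real coefficients.

\section{Background}\label{sec:back}

\subsection{Brody's lemma}
The following is Brody's argument \cite{Bro}, which holds for almost complex structures \cite{KO}. Part (b) is an observation of Demailly \cite{Dem}.

\begin{lma}\label{lma:brody}
Let $(X,J)$ be a closed almost complex manifold with a Riemannian metric. Let $J_k$ be almost complex structures on covering spaces $X_k\to X$ such that $J_k-J\to0$ uniformly with all derivatives. Then $(X,J)$ has an entire curve if either
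\begin{enumerate}
\item[(a)] each $(X_k,J_k)$ has an entire curve, or
\item[(b)] there are non-constant closed connected $J_k$-holomorphic curves of genus $g_k$ and area $a_k$ with $\limsup(2g_k-2)/a_k\leq0$.
\end{enumerate}
\end{lma}
\begin{proof}
In both cases there are $J_k$-holomorphic maps $u_k$ from the unit disc with $|du_k(0)|\to\infty$. This is clear for an entire curve, and hence when $g_k\leq1$. When $g_k\geq2$ the hyperbolic metric has area $2\pi(2g_k-2)$. The squared norm of the derivative is therefore somewhere at least a fixed multiple of $a_k/(2g_k-2)$, and we centre the universal cover at such a point.

Brody's reparametrisation gives maps from discs of radii tending to infinity, with uniformly bounded derivative and derivative of norm one at the origin. By elliptic regularity a subsequence of their projections to $X$ converges smoothly on compact sets. The limit is an entire curve.
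\end{proof}

\subsection{Holomorphic cycles}
A \emph{$J$-cycle} in an almost complex four-manifold, possibly non-compact, is a locally finite sum $C=\sum m_iC_i$. Here the $m_i$ are positive integers and the $C_i$ are distinct images of proper, somewhere injective $J$-holomorphic maps from connected Riemann surfaces. We regard $C$ as a current, and say it is \emph{dual} to a class $[\alpha]$ if $\int_C\beta=\int\alpha\wedge\beta$ for all closed compactly supported two-forms $\beta$. We use three standard facts. In the first two, $J$ is compatible with a symplectic form $\omega$, so $J$-cycles are calibrated by $\omega$.
\begin{enumerate}
\item[(C1)] A weak limit of $J$-cycles with locally bounded area is a $J$-cycle \cite[Proposition 3.3]{T98}. By monotonicity, the supports converge on compact sets.
\item[(C2)] Where such a limit is smooth and of multiplicity one, the approximating cycles are eventually graphs over it and converge smoothly. This is Allard's theorem \cite[Chapter 5]{Sim}.
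\item[(C3)] In a closed almost complex four-manifold with canonical class $K$, we have $C_i\cdot C_j\geq0$ for $i\neq j$ and $C_i^2+K\cdot C_i\geq 2g_i-2$, where $g_i$ is the genus of the domain of $C_i$ \cite[Section 2.6]{MS}.
\end{enumerate}

\subsection{Self-dual harmonic forms}\label{sec:sw}
Let $M$ be a closed connected oriented Riemannian four-manifold with $b^+=1$, and let $\Omega\neq0$ be a closed self-dual two-form. It is unique up to scale. For a dense set of metrics it is transverse to zero as a section of $\Lambda^+$ \cite{Hon}, and we assume this. Its zero set $Z$ is then a union of circles, possibly empty.

On $M\setminus Z$ the form $\Omega$ is symplectic, and the metric determines a compatible $J$ with canonical bundle $K$. The positive spinor bundle of a spin$^c$ structure $\spinc$ splits there as $E\oplus K^{-1}E$, so
\begin{equation}\label{eq:E}
2c_1(E)=c_1(\spinc)+c_1(K)\quad\text{on }M\setminus Z.
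\end{equation}
Perturbing the Seiberg--Witten equations by a large multiple of $\Omega$, as in \cite{T99}, selects one of the two chambers,\begin{thm}[Taubes]\label{thm:taubes}
If the Seiberg--Witten invariant of $\spinc$ in the chamber of $\Omega$ is non-zero, there is a $J$-cycle $C$ in $M\setminus Z$ which is dual to $c_1(E)$ and satisfies $\int_C\Omega<\infty$.
\end{thm}

This is \cite[Theorem 2.2 and Section 7]{T99}. The cycle is obtained there as a limit of curvature forms of connections on $E$, which determines its class. See also Gerig's refinement \cite{Ger}.

We apply it to $M=T^2\times S^2$. Let $F$ and $S$ be the classes of the torus and the sphere, with $F\cdot S=1$, and let $c_1(\spinc_0)$ be Poincar\'e dual to $2F+2S$. By the wall-crossing formula \cite{LL}, the invariants of $\spinc_0$ in the two chambers differ by $\pm1$. Conjugation exchanges the chambers and preserves the invariant up to sign. Hence Theorem \ref{thm:taubes} applies to at least one of $\spinc_0$ and $\overline{\spinc}_0$.

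The area of $C$ is determined cohomologically. Let $\varrho$ be the distance to $Z$. Since $\Omega$ vanishes on $Z$, the Poincar\'e lemma gives a one-form $\lambda$, supported in a small neighbourhood of $Z$, with $|\lambda|=O(\varrho^2)$ and $d\lambda=\Omega$ near $Z$. Then $\Omega'=\Omega-d\lambda$ has compact support in $M\setminus Z$.

\begin{lma}\label{lma:area}
The cycle in Theorem \ref{thm:taubes} satisfies
\[2\int_C\Omega=c_1(\spinc)\cdot[\Omega]+\int_{M\setminus Z}c_1(K)\wedge\Omega'.\]
\end{lma}
\begin{proof}
By \eqref{eq:E} it suffices to show that $\int_Cd\lambda=0$. Choose $\chi_\delta$ equal to $0$ for $\varrho\leq\delta$ and to $1$ for $\varrho\geq2\delta$, with $|d\chi_\delta|=O(1/\delta)$. Stokes's theorem gives $\int_C\chi_\delta\,d\lambda=-\int_Cd\chi_\delta\wedge\lambda$. By transversality $|\Omega|$ is comparable to $\varrho$ near $Z$. So the right-hand side is bounded by a constant times $\int_{C\cap\{\varrho\leq2\delta\}}\Omega$, which tends to zero with $\delta$.
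\end{proof}

\section{Comparison with a loop of symplectomorphisms}\label{sec:max}

\begin{ass}\label{ass}
Let $(X,\omega)$ be a closed connected symplectic manifold of dimension $2n$, with $\omega$ vanishing on $\pi_2(X)$. Let $J$ be tame. Let $\phi_t$, $t\in S^1$, be a smooth loop of symplectomorphisms with $\phi_0=\mathrm{Id}$.
\end{ass}

Fix a Riemannian metric on $X$.

\subsection{The Cauchy--Riemann equations}
Put
\[J_t=(d\phi_t)^{-1}\circ J\circ d\phi_t,\qquad \xi_t=(d\phi_t)^{-1}(\partial_t\phi_t).\]
Each $J_t$ is tame. If $u(s,t)=\phi_t(v(s,t))$ then $\partial_su=d\phi_t(\partial_sv)$ and $\partial_tu=d\phi_t(\partial_tv+\xi_t(v))$. So $u$ is $J$-holomorphic if and only if
\begin{equation}\label{eq:full}
\partial_sv+J_t(v)\big(\partial_tv+\xi_t(v)\big)=0.
\end{equation}

The space of tame structures is contractible. Choose a smooth family $J_{\rho,t}$ of them, $(\rho,t)\in[0,1]\times S^1$, with $J_{0,t}=J$ and $J_{1,t}=J_t$. Choose also a smooth family of functions $\beta_R\colon\RR\to[0,1]$, $R\geq0$, such that
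\begin{itemize}
\item $\beta_0=0$, and $\beta_R$ is supported in $[-R-1,R+1]$;
\item $\beta_R=1$ on $[-R,R]$ when $R\geq1$.
\end{itemize}
The truncated equation is
\begin{equation}\label{eq:trunc}
\partial_sv+J_{\beta_R(s),t}(v)\big(\partial_tv+\beta_R(s)\xi_t(v)\big)=0.
\end{equation}
For large $|s|$ it says that $v$ is $J$-holomorphic, so it extends to the Riemann sphere $S^2=(\RR\times S^1)\cup\{\pm\infty\}$. Let $\mathcal{M}_R$ be the space of smooth nullhomotopic solutions $v\colon S^2\to X$.

\subsection{A maximum principle}
For a smooth contractible loop $c$, let $\mA(c)$ be the integral of $\omega$ over a spanning disc. It is independent of the disc by Assumption \ref{ass}.

\begin{lma}\label{lma:action}
For each $L$, the function $\mA$ is bounded on the set of contractible loops with $\int_{S^1}|\dot c|^2\leq L$.
\end{lma}
\begin{proof}
This set is precompact in $C^0$ by the Arzel\`a--Ascoli theorem. So each member is uniformly close to one of finitely many members. Two nearby members are joined by an annulus of short geodesics, whose area is bounded in terms of their lengths.
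\end{proof}

\begin{prp}\label{prp:max}
There is a constant $\Lambda$, independent of $R$, such that $|dv|\leq\Lambda$ on $\RR\times S^1$ for every $v\in\mathcal{M}_R$. Moreover, for each $R_0$ the set of pairs $(R,v)$ with $R\leq R_0$ and $v\in\mathcal{M}_R$ is compact in the $C^\infty$ topology on $S^2$.
\end{prp}
\begin{proof}
Equation \eqref{eq:trunc} reads $\partial_tv=J_{\beta_R,t}\,\partial_sv-\beta_R\xi_t$. The structures $J_{\rho,t}$ form a compact tame family and $\xi_t$ is bounded. Hence there are $c_1,c_2>0$, independent of $R$ and $v$, with
\[\omega(\partial_sv,\partial_tv)\geq c_1|dv|^2-c_2.\]
Set
\[a(s)=\mA(v(s,\cdot))=\int_{(-\infty,s]\times S^1}v^*\omega,\qquad e(s)=\int_{S^1}|dv(s,t)|^2\,dt.\]
Then
\begin{equation}\label{eq:ode}
a'(s)\geq c_1e(s)-c_2,\qquad \lim_{s\to\pm\infty}a(s)=0.
\end{equation}
Thus $|a|$ attains its maximum at some $s_0$, where $a'(s_0)=0$ and therefore $e(s_0)\leq c_2/c_1$. Lemma \ref{lma:action} bounds $|a(s_0)|$ by a constant $a_0$ independent of $R$ and $v$. So $|a|\leq a_0$ everywhere, and integrating \eqref{eq:ode} gives
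\begin{equation}\label{eq:local}
\int_{[s-1,s+1]\times S^1}|dv|^2\leq\frac{2a_0+2c_2}{c_1}\quad\text{for all }s.
\end{equation}

Suppose the derivatives were unbounded along a sequence of solutions. Rescale each at a point where $|dv|$ is maximal; such a point exists because $|dv|\to0$ as $s\to\pm\infty$. We may take the $\beta_R$ to have derivatives of each order bounded independently of $R$. A subsequence then converges to a non-constant plane, holomorphic for one of the $J_{\rho,t}$, which has finite energy by \eqref{eq:local}. By removal of singularities \cite[Theorem 4.1.2]{MS} it extends to a sphere of positive symplectic area. This contradicts Assumption \ref{ass}.

For $R\leq R_0$, the two discs $|s|\geq R_0+1$ are $J$-holomorphic and have area at most $a_0$. So the total energy is bounded. The same rescaling argument, now in a metric on $S^2$, bounds the derivative on all of $S^2$. Elliptic regularity gives compactness.
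\end{proof}

The argument needs no bound on the growth of $\mA$ in terms of length. This is why no hypothesis on the Dehn function appears.

\section{Cylinders through prescribed points}\label{sec:cyl}

We use the following standard consequence of the Sard--Smale theorem. Consider a Fredholm problem of index zero depending on $R\in[0,R_0]$, whose total solution set is compact. If it has exactly one solution at $R=0$, and that solution is regular, then it has a solution at $R=R_0$. Otherwise a small perturbation, trivial at both ends, would cut out a compact one-manifold with one boundary point.

We work with nullhomotopic maps $S^2\to X$ of a high Sobolev class, on which \eqref{eq:trunc} is Fredholm of index $2n$. For $R=0$ the solutions have zero area, so they are the constant maps. The linearisation at a constant map is the $\bar\partial$-operator on a trivial bundle over $S^2$. It is surjective, and its kernel consists of the constants.

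\begin{thm}\label{thm:loop}
Under Assumption \ref{ass}, for every $x\in X$ there is a $J$-holomorphic map $u\colon\RR\times S^1\to X$ with bounded derivative and $u(0,0)=x$, whose loops $u(s,\cdot)$ are freely homotopic to $t\mapsto\phi_t(x)$.
\end{thm}
\begin{proof}
Add the condition $v(0,0)=x$ to \eqref{eq:trunc}. The resulting problem has index zero and a unique, regular solution at $R=0$. By Proposition \ref{prp:max} it has a solution $v_R$ for every $R$, and $|dv_R|\leq\Lambda$.

By elliptic regularity a subsequence converges smoothly on compact sets, as $R\to\infty$, to a solution $v$ of \eqref{eq:full}. It satisfies $v(0,0)=x$ and $|dv|\leq\Lambda$, and its loops $v(s,\cdot)$ are contractible. Take $u(s,t)=\phi_t(v(s,t))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nil}]
The manifold $X$ is aspherical. Write $\gamma=\exp(\zeta)$, with $\zeta$ central, and put $\phi_t(\Gamma g)=\Gamma\exp(t\zeta)g$. This is well defined because $\zeta$ is central. It preserves $\omega$ because $\omega$ is left-invariant, and it is a loop because $\gamma\in\Gamma$. Its orbits represent $\gamma$. Apply Theorem \ref{thm:loop}. The cylinder is non-constant since $\gamma\neq1$, so its composition with $\CC\to\RR\times S^1$ is an entire curve.
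\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:torus}]
Let $d=2n$, let $e_1,\ldots,e_d$ be a basis of the lattice, and let $\phi^i_t$ be translation by $te_i$. Given $x,y\in T^d$, we seek $(t_1,\ldots,t_d)\in(S^1)^d$ and nullhomotopic solutions $v_i$ of \eqref{eq:trunc} for the loops $\phi^i$ such that
\begin{align*}
v_1(0,0)&=x,\\
v_{i+1}(0,0)&=v_i(0,t_i)+t_ie_i\qquad(1\leq i<d),\\
y&=v_d(0,t_d)+t_de_d.
\end{align*}
The index of this problem is $d^2+d-d(d+1)=0$. At $R=0$ the $v_i$ are constant, and it reduces to $x+\sum t_ie_i=y$. This has exactly one solution, which is regular. By Proposition \ref{prp:max} there is a solution for every $R$, with derivatives bounded independently of $R$.

Let $R\to\infty$ along a subsequence on which the $t_i$ and the $v_i$ converge. We obtain $J$-holomorphic cylinders $u_i(s,t)=v_i(s,t)+te_i$ with
\[u_1(0,0)=x,\qquad u_{i+1}(0,0)=u_i(0,t_i),\qquad u_d(0,t_d)=y.\]
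They are non-constant, since their loops represent the $e_i$. The Kobayashi pseudodistance \cite{KO} vanishes between two points of an entire curve, so by the triangle inequality it vanishes between $x$ and $y$.
\end{proof}

\section{Arbitrary symplectic forms on torus bundles}\label{sec:neck}

From now on $(X,\omega,J)$ is as in Theorem \ref{thm:four}. We orient $X$ by $\omega^2$ and use the metric $g=\omega(\cdot,J\cdot)$, for which $\omega$ is self-dual.

\subsection{Reductions}
We may replace $X$ by a finite cover. Abelian subgroups of $\mathrm{GL}(2,\ZZ)$ are virtually cyclic. So we may assume that the monodromy lies in $\mathrm{SL}(2,\ZZ)$ and is trivial along one circle factor of the base. Then $X$ fibres over the other circle with fibre $T^3$.

The canonical class of $(X,\omega)$ is torsion. Indeed, oriented $T^2$-bundles over $T^2$ are minimal and carry symplectic forms of Kodaira dimension zero. The Kodaira dimension depends only on the oriented smooth manifold, and a minimal symplectic four-manifold has Kodaira dimension zero exactly when its canonical class is torsion. See \cite{Gei,Li}.

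By Lemma \ref{lma:brody}(a) we may also assume that $[\omega]$ is rational, since $(\omega,J)$ is a smooth limit of compatible pairs with this property.

Let $\tX\cong T^3\times\RR$ be the infinite cyclic cover, $h\colon\tX\to\RR$ the lifted fibration, and $\tau$ the deck transformation with $h\circ\tau=h+1$. Write
\[\tX_I=h^{-1}(I),\qquad Y=h^{-1}(0),\qquad V=\int_X\omega^2.\]

\begin{lma}\label{lma:square}
Let $M$ be a closed oriented four-manifold containing a three-torus whose complement is either $T^3\times\RR$ or two copies of $T^2\times\RR^2$. If $a,b\in H^2(M)$ agree on this three-torus, then $a^2=2a\cdot b-b^2$.
\end{lma}
\begin{proof}
The class $a-b$ has a representative compactly supported in the complement, whose intersection form vanishes. So $(a-b)^2=0$.
\end{proof}

Since $V>0$, the lemma shows that $[\omega|_Y]\neq0$. This class is rational. After rescaling $\omega$, we can therefore identify $Y$ with $T^2\times S^1$ so that $[\omega|_Y]$ is pulled back from $T^2$ and has integral one on $F=T^2\times\{\mathrm{pt}\}$. The class of the $S^1$ factor is Poincar\'e dual to $[\omega|_Y]$, up to sign, so the monodromy preserves it.

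\subsection{Capping off the cyclic cover}

\begin{lma}\label{lma:caps}
For each integer $\ell\geq1$ there is a Riemannian manifold
\[M_\ell=W_-\cup\tX_{[0,\ell]}\cup W_+\cong T^2\times S^2,\qquad W_\pm\cong T^2\times D^2,\]
with a closed self-dual form $\Omega_\ell$ transverse to zero, such that the metric and the form restrict to $g$ and $\omega$ on a neighbourhood of $\tX_{[0,\ell]}$. The caps $W_\pm$, with their metrics and forms, do not depend on $\ell$.
\end{lma}
\begin{proof}
Attach a copy of $T^2\times D^2$ along $Y$ to each of $\tX_{[0,\infty)}$ and $\tX_{(-\infty,0]}$. Extend $g$ over both, and extend $\omega$ as a closed form. This is possible because $[\omega|_Y]$ is pulled back from $T^2$. Move the second cap by $\tau^k$, and attach the two caps to $\tX_{[0,k]}$. We get a closed Riemannian manifold $P_k$ with a closed form $\eta_k$.

The gluing map of the two caps preserves the class of $\partial D^2$. It is isotopic to a linear map of $T^3$ with this property, and such a map extends over $T^2\times D^2$. Hence $P_k\cong T^2\times S^2$, and the image of $H^2(P_k)\to H^2(Y)$ is spanned by $[\omega|_Y]$.

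The anti-self-dual part $\eta_k^-$ is supported in the caps, so its $L^2$-norm is independent of $k$. By Hodge theory there is an orthogonal decomposition $\eta_k^-=\theta+d^-b$, with $\theta$ closed and anti-self-dual. Stokes's theorem gives $\|db\|^2=2\|d^-b\|^2$. Therefore
\[\sigma_k=\eta_k-\theta-db\]
is closed and self-dual, and $\|\sigma_k-\eta_k\|_{L^2}$ is bounded independently of $k$.

It follows that there is an integer $j$, with $3\leq j\leq k-3$, such that $\sigma_k-\omega$ has $L^2$-norm $O(k^{-1/2})$ on $\tX_{[j-3,j+3]}$. This difference is harmonic there, and the metric is periodic. By elliptic estimates its $C^1$-norm on $B=\tX_{[j-2,j+2]}$ is also $O(k^{-1/2})$.

Fix a large $k$. Perturb the metric of $P_k$ slightly, so that $\sigma_k$ moves to a nearby closed self-dual form $\sigma$ which is transverse to zero. Divide $\sigma$ by $\int_F\sigma$, which is close to one. Now $\sigma-\omega$ is exact on $B$ and as small as we please. Since $B$ is isometric to a fixed copy of $T^3\times[-2,2]$, we have $\sigma-\omega=db'$ there with $b'$ small.

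Choose a fixed cut-off $\chi$, supported in $\tX_{(j-1,j+1)}$ and equal to one near $h^{-1}(j)$. The closed form $\Omega=\sigma-d(\chi b')$ satisfies $\Omega^2>0$ on $B$ and equals $\omega$ near $h^{-1}(j)$. At a point where $\Omega^2>0$, the inner products making $\Omega$ self-dual form a contractible space. So we can change the metric inside $B$ to make $\Omega$ self-dual everywhere, with the metric equal to $g$ near $h^{-1}(j)$.

Cut $P_k$ along $h^{-1}(j)$ and call the pieces $W_\pm$. Insert $\tX_{[0,\ell]}$ between them, using powers of $\tau$. The result is $T^2\times S^2$, for the same reason as before.
\end{proof}

\subsection{Long curves}

\begin{prp}\label{prp:cross}
There is a constant $c_0$ such that, for all large $\ell$, there is a $J$-cycle in $\tX_{(0,\ell)}$ which is dual to $[\omega]$ and has area at most $\ell V/2+c_0$.
\end{prp}
\begin{proof}
Let $c=c_1(\spinc_0)\in H^2(M_\ell)$, as in Section \ref{sec:sw}. Then $c^2=8$ and $c|_Y=2[\omega|_Y]$. Lemma \ref{lma:square}, applied to $c$ and $2[\Omega_\ell]$, gives
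\[c\cdot[\Omega_\ell]=[\Omega_\ell]^2+2=\ell V+\text{const}.\]

The term $\int c_1(K)\wedge\Omega_\ell'$ in Lemma \ref{lma:area} is independent of $\ell$. To see this, choose a connection on the canonical bundle of $X$, lift it to $\tX$, and extend it once and for all over $W_\pm\setminus Z$. The caps then contribute a constant. The middle contributes $\ell\,c_1(K_X)\cdot[\omega]=0$.

Theorem \ref{thm:taubes} applies to $\spinc_0$ or to $\overline{\spinc}_0$. By Lemma \ref{lma:area} the resulting cycle has
\[2\int_C\Omega_\ell=\pm\ell V+O(1),\]
with the plus sign for $\spinc_0$. The left-hand side is non-negative, so for large $\ell$ the theorem must apply to $\spinc_0$.

On $\tX_{(0,\ell)}$ the class $c_1(K)$ vanishes, so \eqref{eq:E} gives $c_1(E)=c/2=[\omega]$ there. The restriction of $C$ to $\tX_{(0,\ell)}$ is the required cycle.
\end{proof}

The coefficient $V/2$ matters. By Lemma \ref{lma:square}, it is exactly the area per period at which a closed cycle of this kind has self-intersection zero.

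\section{Closing up the curves}\label{sec:close}

\subsection{A recurrent cycle}
For a $J$-cycle $C$, let $C^{(m)}$ be the sum of its components of multiplicity exactly $m$, each taken once. Thus $C=\sum_m mC^{(m)}$.

\begin{prp}\label{prp:rec}
There is a $J$-cycle $C$ in $\tX$, dual to $[\omega]$, such that:
\begin{enumerate}
\item[(i)] for each $r$, the area of $C$ in $\tX_{[r,r+k]}$ is at most $kV/2+o(k)$ as $k\to\infty$;
\item[(ii)] along some sequence $k\to\infty$ we have $\tau^{-k}C\to C$, and $\tau^{-k}C^{(m)}\to C^{(m)}$ for every $m$, as currents.
\end{enumerate}
\end{prp}
\begin{proof}
Let $\mP$ be the space of positive two-dimensional currents on $\tX$, not necessarily closed. Positive means non-negative on every test form which is non-negative on all complex lines. In the weak topology $\mP$ is separable and metrisable, and closed subsets with locally uniformly bounded mass are compact.

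Choose a smooth compactly supported $f\geq0$ with $\sum_{i\in\ZZ}f\circ\tau^i=1$. The function $\mu(T)=T(f\omega)$ is continuous and non-negative on $\mP$. Let $T_\ell\in\mP$ be the cycle of Proposition \ref{prp:cross}, extended by zero, and define probability measures on $\mP$ by
\[\nu_\ell=\frac1\ell\sum_{j=0}^{\ell-1}\delta_{\tau^{-j}T_\ell}.\]
For every $i\in\ZZ$ we have
\[\int\mu(\tau^{-i}T)\,d\nu_\ell(T)\leq\frac V2+\frac{c_0}{\ell}.\]
The sets $\{T:\mu(\tau^{-i}T)\leq2^{|i|}A\text{ for all }i\}$ are compact, and by Markov's inequality their complements have $\nu_\ell$-measure $O(1/A)$. By Prokhorov's theorem a subsequence of the $\nu_\ell$ converges to a probability measure $\nu$. It is $\tau$-invariant and satisfies $\int\mu\,d\nu\leq V/2$.

Let $\mC_i\subset\mP$ consist of the currents whose restriction to $\tX_{(-i,i)}$ is a $J$-cycle dual to $[\omega]$. This set is closed by (C1), and $\nu_\ell(\mC_i)\to1$. Hence $\nu(\mC_i)=1$ for all $i$. So $\nu$-almost every current is a $J$-cycle in $\tX$ dual to $[\omega]$.

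By Birkhoff's ergodic theorem the averages $k^{-1}\sum_{i=0}^{k-1}\mu(\tau^{-i}C)$ converge almost everywhere, to a function with integral at most $V/2$. The limit is therefore at most $V/2$ on a set of positive measure. The cycles in this set satisfy (i).

The maps $C\mapsto C^{(m)}$ commute with $\tau$. They are also Borel. Indeed, the area density of $C$ at $x$ is a Borel function of $(C,x)$, and $mC^{(m)}$ is the restriction of $C$ to the set where this density equals $m$. Apply the Poincar\'e recurrence theorem to the image of $\nu$ under
\[C\mapsto(C,C^{(1)},C^{(2)},\ldots),\]
which takes values in a separable metrisable space. It follows that almost every $C$ satisfies (ii).
\end{proof}

\subsection{Closed cycles in finite covers}
Write $X_k=\tX/\langle\tau^k\rangle$, a $k$-fold cover of $X$.

\begin{lma}\label{lma:close}
Along a sequence $k\to\infty$ there are almost complex structures $J_k$ on $X_k$, with $J_k-J\to0$ uniformly with all derivatives, and $J_k$-cycles in $X_k$ whose Poincar\'e duals $A_k$ satisfy
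\begin{equation}\label{eq:Ak}
A_k\cdot[\omega]\leq\frac{kV}{2}+o(k),\qquad A_k^2=2A_k\cdot[\omega]-kV.
\end{equation}
\end{lma}
\begin{proof}
Take $C$ and the sequence from Proposition \ref{prp:rec}. The singular points of the support of $C$ are discrete. By Sard's theorem we can choose $r$ and $\varepsilon>0$ so that the support meets $\tX_{[r-3\varepsilon,r+3\varepsilon]}$ in finitely many disjoint embedded annuli, on which $h$ is a submersion. Put $U=\tX_{[r-2\varepsilon,r+2\varepsilon]}$.

The cycles $\tau^{-k}C$ have uniformly bounded area near $U$. By monotonicity, the multiplicities of their components which meet $U$ are bounded independently of $k$. Apply (C1) and (C2) to $\tau^{-k}C^{(m)}\to C^{(m)}$ for each of these finitely many $m$. For large $k$ we find that, near $U$, the cycle $\tau^{-k}C$ consists of one graph over each annulus of $C$. Each graph has the same multiplicity as its annulus and converges to it smoothly.

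Multiply the normal sections defining these graphs by a fixed cut-off function. This gives disjoint annuli which agree with $\tau^{-k}C$ for $h\leq r-\varepsilon$ and with $C$ for $h\geq r+\varepsilon$. In $X_k$ they join the two ends of $C\cap\tX_{[r+\varepsilon,\,r+k-\varepsilon]}$, with matching multiplicities, to form a closed cycle.

The new annuli converge smoothly to $J$-holomorphic ones and are $J$-holomorphic near their ends. So there are bundle automorphisms of $TX_k$, equal to the identity outside the image of $U$ and converging smoothly to the identity, which carry their tangent planes to complex lines. Conjugating $J$ by these automorphisms gives $J_k$.

The annuli have bounded area, so the inequality in \eqref{eq:Ak} follows from Proposition \ref{prp:rec}(i). On a fibre away from $U$, the class $A_k$ agrees with $[\omega]$. Since $\int_{X_k}\omega^2=kV$, the equality follows from Lemma \ref{lma:square}.
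\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:four}]
Suppose that $(X,J)$ has no entire curve. Write the cycle of Lemma \ref{lma:close} as $\sum m_i\Sigma_i$, and let $g_i$ be the genus of the domain of $\Sigma_i$. For large $k$, Riemannian and symplectic area are uniformly comparable on $J_k$-holomorphic curves. By Lemma \ref{lma:brody}(b) there is therefore a $\delta>0$ such that
\[2g_i-2\geq\delta\int_{\Sigma_i}\omega\]
for all large $k$ and all $i$. The canonical class of $X_k$ is torsion, so (C3) gives
\[A_k^2\geq\sum m_i^2\,\Sigma_i^2\geq\sum m_i^2(2g_i-2)\geq\delta\,A_k\cdot[\omega]\geq0.\]
The equality in \eqref{eq:Ak} now implies $A_k\cdot[\omega]\geq kV/2$, and hence
\[A_k^2\geq\delta kV/2.\]
But \eqref{eq:Ak} also gives $A_k^2\leq o(k)$. This contradiction proves the theorem.
\end{proof}

\end{document}
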